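\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[Regularity of complex optimal transport]{Dimension-free regularity of complex and real optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a regularity theory for the complex optimal transport problem of
Berman and Witt Nystr\"om, in which the transport map is the moment map of a
singular metric on a line bundle over a possibly singular variety. Suppose that
the source and the target are bounded perturbations, of total ratio $\Lambda$,
of a smooth volume form and of a log-concave weight. We show that the map is
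H\"older continuous along the torus orbits, with exponent $1/(4\sqrt{\Lambda})$,
and Lipschitz continuous along them if the perturbations are Dini continuous.
Neither the exponent nor the constants depend on the dimension. The result is
new already for toric varieties, where it gives dimension-free estimates for
Brenier maps. We also show that the exponent in Caffarelli's interior
$C^{1,\alpha}$ theorem for the real Monge-Amp\`ere equation can be taken
independent of the dimension, and that its optimal value is comparable to
$\Lambda^{-1/2}$, uniformly in all dimensions $n\geq3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

The theory of optimal transport for the quadratic cost rests on two theorems.
Brenier's theorem \cite{Br,M1} provides a convex function whose gradient sends
one given probability density on $\R^n$ to another. Caffarelli's theorem
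\cite{C1,C2} says that this gradient is locally H\"older continuous, provided
that both densities lie between positive constants and that the target domain is
convex. The known proofs of the second theorem normalize the sublevel sets of
the potential by John's lemma. The exponents that they produce tend to zero as
the dimension grows (see \cite{FM} for an explicit value).

Berman and Witt Nystr\"om \cite{BWN} found a complex counterpart of the first
theorem. A torus $T$ acts on a polarized variety $(X,L)$, convex functions are
replaced by invariant positively curved metrics $\phi$ on $L$, and the gradient
is replaced by the moment map $m_\phi$, with values in the moment polytope $P$.
The transport equation becomes
\begin{equation}\label{eq:gMA}
MA_g(\phi)=\mu,
\end{equation}
where $g$ is a weight on $P$, $\mu$ is a measure on $X$, and $MA_g(\phi)$ is a
pluripotential extension of the measure $g(m_\phi)MA(\phi)$. Brenier's problem
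is the case when $X$ is toric, and K\"ahler-Ricci solitons arise from
exponential weights.

The Yau-Tian-Donaldson correspondence for solitons proposed in \cite{BWN} has
since been established \cite{DS,HL,BLXZ}, and equations with smooth weights are
by now well understood \cite{Z,HL}. The counterpart of Caffarelli's theorem has
been missing. In fact $MA_g(\phi)$ is constructed in \cite{BWN} without
defining $m_\phi$ pointwise, and it was not known whether the transport map is
continuous, or even defined everywhere. The recent Schauder estimate of Li, Wang
and Zheng \cite{LWZ} for the unweighted equation does not answer this, because
the density of $MA(\phi)$ involves $g(m_\phi)$, which a priori is only bounded.
John's lemma is not available either.

In this paper we prove the complex regularity theorem by a method that uses no
normalization of sublevel sets. As a consequence the dimension disappears from
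the estimates, also in the classical real setting.

\subsection{Regularity of the complex transport map}\label{sub:main}

Let $X$ be a projective manifold of dimension $n$ and $L$ a semi-ample and big
line bundle. Singular polarized varieties are included by passing to an
equivariant resolution. Let $T$ be a real torus of rank $r$ acting
holomorphically on $(X,L)$, and effectively on $X$. For $s\in\R^r$ let
$\gamma_s$ be the action of the element $(e^{s_1/2},\dots,e^{s_r/2})$ of the
complexified torus. Denote by $PSH(X,L)^T$ the set of invariant, possibly
singular, metrics with positive curvature current, written additively.

If $\phi\in PSH(X,L)^T$ and $\phi(x)>-\infty$, then
$s\mapsto(\gamma_s^*\phi-\phi)(x)$ is a convex function with subgradients in
$P$. We let $m_\phi(x)$ be its gradient at $s=0$. By Fubini's theorem this
exists for almost every $x$. Here and below ``almost every'' refers to Lebesgue
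measure.

Let $MA(\phi)$ be the normalized non-pluripolar Monge-Amp\`ere measure
\cite{BEGZ}, $MA(\phi)_\ac$ its absolutely continuous part, and $\nu$ the
Duistermaat-Heckman probability measure on $P$. Let $g\geq0$ be a bounded Borel
function on $P$ and $\mu$ an invariant measure with $\mu(X)=\int g\,d\nu$. We
call $\phi\in PSH(X,L)^T$ a \emph{transport potential} for $(\mu,g)$ if
\[
g(m_\phi)\,MA(\phi)_\ac=\mu .
\]
When $g$ is continuous and $\mu$ is absolutely continuous, every solution of
\eqref{eq:gMA} is a transport potential (Proposition \ref{prop:ac}). We do not
require $\phi$ to be bounded or to have full mass.

Our data will be perturbations of reference data of the following two kinds.
\begin{itemize}
\item An invariant measure $\mu_0$ is \emph{$\kappa$-regular}, where
$\kappa>0$, if it has a positive density whose logarithm is locally integrable
on the locus of locally free orbits, and if
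\[
s\mapsto\log\frac{\gamma_s^*\mu_0}{\mu_0}(x)+\frac{\kappa}{2}|s|^2
\]
is convex for almost every $x$. This is an upper bound on the Ricci curvature of
$\mu_0$ along the orbits. Every smooth invariant volume form is
$\kappa$-regular for some $\kappa$.
\item An upper semi-continuous log-concave function $g_0\geq0$ has \emph{width
at most $D$} if either its support has diameter at most $D$, or
$g_0(p)e^{|p|^2/2D^2}$ is log-concave. An example is the indicator function of
a convex body of diameter $D$.
\end{itemize}

\begin{thm}\label{thm:holder}
Let $\mu=f\mu_0$ and $g=g_1g_0$, where $\mu_0$ is $\kappa$-regular, $g_0$ has
width at most $D$, and $f,g_1$ are positive measurable functions with
\[
\Lambda:=\frac{\sup f}{\inf f}\cdot\frac{\sup g_1}{\inf g_1}<\infty .
\]
Let $\phi$ be a transport potential for $(\mu,g)$. Then $m_\phi(x)$ exists at
every point $x$ where $\phi$ is finite, and for all $s\in\R^r$
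\begin{equation}\label{eq:holder}
|m_\phi(\gamma_sx)-m_\phi(x)|\leq CD\sqrt{1+\log\Lambda}\;(t^\alpha+t),
\qquad t=\sqrt{\kappa}\,|s|,\quad \alpha=\frac{1}{4\sqrt{\Lambda}} .
\end{equation}
Here $C$ is a numerical constant.
\end{thm}

Nothing else about $X$, $L$ or $T$ enters the estimate. Some convexity of the
target is needed, since Brenier maps onto non-convex domains can be
discontinuous \cite{C2}.

A \emph{Dini modulus} is a continuous non-decreasing function $\varpi\geq0$
with $\int_0^1\varpi(t)\,dt/t<\infty$.

\begin{thm}\label{thm:lip}
In the situation of Theorem \ref{thm:holder}, suppose moreover that
\[
|\log f(\gamma_sx)-\log f(x)|\leq\varpi(|s|),\qquad
|\log g_1(p)-\log g_1(p')|\leq\varpi(|p-p'|)
\]
for a Dini modulus $\varpi$. Then
$|m_\phi(\gamma_sx)-m_\phi(x)|\leq C|s|$, where $C$ depends only on
$\kappa,D,\Lambda$ and $\varpi$.
\end{thm}

These estimates along the orbits lead to regularity in all directions.

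\begin{thm}\label{thm:global}
In the situation of Theorem \ref{thm:holder}, $m_\phi$ is continuous on every
open set where $\phi$ is finite and continuous.

Suppose that $L$ is ample, that $g$ is continuous and positive on $P$, and that
$\mu=f\,dV$ for a smooth volume form $dV$, with $\log f$ bounded. Let $\phi$
solve \eqref{eq:gMA}. Then $m_\phi:X\to P$ is H\"older continuous. If $f$ and
$g$ are of class $C^\beta$, where $0<\beta<1$, then $\phi$ is of class
$C^{2,\beta}$.
\end{thm}

The last statement combines the preceding one with \cite{LWZ}. That paper is
not used anywhere else.

As an illustration, let $\phi$ be a K\"ahler-Ricci soliton on a Fano variety
$Y$ with log terminal singularities, and let $T$ be the torus generated by the
soliton field. By \cite[Theorem 1.3]{BWN} the metric $\phi$ is continuous and
solves \eqref{eq:gMA} with $g$ an exponential and $\mu=e^{-\phi}$. If $\phi_0$
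is a smooth invariant metric on $-K_Y$, then $\mu_0=e^{-\phi_0}$ is
$\kappa$-regular for some $\kappa$, and $\log f=\phi_0-\phi$ is bounded and
Lipschitz along the orbits. Hence the Hamiltonian of the soliton field is
continuous across the singularities of $Y$, and the field has bounded length.

\subsection{Applications to the real Monge-Amp\`ere equation}

The toric case gives the following.

\begin{thm}\label{thm:brenier}
Let $fe^{-V}dx$ and $g_1g_0\,dp$ be probability measures on $\R^n$, where
$V-\kappa|x|^2/2$ is concave, $g_0$ has width at most $D$, and $\Lambda<\infty$
is defined as in Theorem \ref{thm:holder}. Then the Brenier map $\nabla u$ from
the first measure to the second satisfies
\[
|\nabla u(x)-\nabla u(x')|\leq CD\sqrt{1+\log\Lambda}\;(t^\alpha+t),
\qquad t=\sqrt\kappa\,|x-x'|,\quad\alpha=\frac1{4\sqrt\Lambda},
\]
with a numerical constant $C$. If $\log f$ and $\log g_1$ have a Dini modulus of
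continuity $\varpi$, then $\nabla u$ is Lipschitz, with a constant depending
only on $\kappa,D,\Lambda$ and $\varpi$.
\end{thm}

Dimension-free estimates for Brenier maps go back to Caffarelli's contraction
theorem \cite{C3} and to Kolesnikov's H\"older estimates \cite{Ko}. Both require
convexity and concavity assumptions on the densities themselves. Perturbed
densities are studied in \cite{CFJ}, and in \cite{FMS} for a different
transport map. We recall that Lipschitz bounds for the Brenier map, for
compactly supported log-concave targets and for log-Lipschitz perturbations,
have been taken up in recent preprints of Gw\'o\'zd\'z. We have not been able to
consult these, and we claim no priority for those special cases. We know of no
earlier dimension-free H\"older estimate for merely bounded perturbations.

The method also localizes, and determines the order of magnitude of the best
exponent in Caffarelli's theorem \cite{C1}.

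\begin{thm}\label{thm:local}
Let $u$ be a strictly convex function on a convex domain in $\R^n$ with
\begin{equation}\label{eq:pinch}
1\leq\det D^2u\leq\Lambda
\end{equation}
in the sense of Alexandrov. Then $u\in C^{1,\alpha}_{loc}$ for
$\alpha=1/(4\sqrt\Lambda)$, and also for every $\alpha<1/\Lambda$.

Conversely, there is a numerical constant $C$ with the following property. For
all $n\geq3$ and $\Lambda>C^2$ there is a strictly convex solution of
\eqref{eq:pinch} on $\R^n$ which is not in $C^{1,\alpha}_{loc}$ for
$\alpha=C/\sqrt\Lambda$.
\end{thm}

In this local statement only the exponent is dimension-free. The
$C^{1,\alpha}$ norm depends on $n$ and on the modulus of convexity of $u$. We do
not determine the best numerical constant in the exponent, and we do not treat
regularity up to the boundary of a bounded source domain.

\subsection{The method}

Fix a direction in $\R^r$. On each orbit, take two supporting lines of $\phi$,
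round off the corner between them by a prescribed amount, and let $\cR\phi$ be
the supremum of all these rounded corners. The equality $\cR\phi=\phi$ is a
quantitative $C^1$ estimate. By Kiselman's minimum principle \cite{Ki},
$\cR\phi$ is again a positively curved metric. Where $\cR\phi>\phi$, the optimal
supporting lines touch $\phi$ at points where $\phi$ is nearly flat along the
orbit, so the equation makes $\phi$ strongly curved in the transverse
directions. The function $\cR\phi$ inherits this transverse curvature and is
also strongly curved along the orbit. Thus it has more Monge-Amp\`ere mass than
is available. The transverse directions enter only through the concavity of
$\log\det$, which is why their number is irrelevant.

The supporting lines are a two-sided version of the envelopes $P_\lambda\phi$
of \cite{RWN,BWN}. The argument is related to the maximum principles for second
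differences in \cite{C3,Ko} and to the multi-point maximum principles of
\cite{Kor,AC}. The example in Theorem \ref{thm:local} is a three-dimensional
variant of Wang's construction \cite{W}.

\subsubsection*{Organization of the paper}
Section \ref{sec:pp} relates $MA_g$ to the pointwise moment map and derives a
comparison principle. The main step is Proposition \ref{prop:sub} in Section
\ref{sec:round}. Theorems \ref{thm:holder}--\ref{thm:global} are proved in
Section \ref{sec:proofs}, and the real theorems in Section \ref{sec:real}.

\section{The moment map of a singular metric}\label{sec:pp}

\subsection{Pluripotential preliminaries}

For a plurisubharmonic (psh) function $u$ on a domain in $\C^n$, let $H(u)$ be
the density of the absolutely continuous part of the matrix-valued measure
$(u_{j\bar k})$. Call $x$ \emph{good} for $u$ if $u(x)>-\infty$ and $x$ is a
Lebesgue point of this measure. Almost every point is good. Define $c_n$ by
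$(dd^cu)^n=c_n\det(u_{j\bar k})\,dV$ for smooth $u$.

\begin{lem}\label{lem:hess}
Let $u$ be psh.
\begin{enumerate}
\item Let $w$ be psh or $C^2$, with $w\leq u$ near $x$ and $w(x)=u(x)$. If $x$
is good for both functions, then $H(u)(x)\geq H(w)(x)$.
\item If psh functions $u_j$ tend to $u$ in $L^1_{loc}$, then
$\det H(u)\geq\liminf\det H(u_j)$ almost everywhere.
\item The absolutely continuous part of the non-pluripolar measure $(dd^cu)^n$
has density $c_n\det H(u)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Jensen's formula, the mean of $u$ over the sphere of radius $t$ about a good
point $x$ is $u(x)+t^2\tr H(u)(x)/n+o(t^2)$. Applying this after every linear
change of coordinates gives (1).

For a semi-positive matrix $H$ we have
\begin{equation}\label{eq:lin}
n(\det H)^{1/n}=\inf_a\tr(aH),
\end{equation}
where $a$ runs through a countable dense set of positive matrices of determinant
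one. For each such $a$, Fatou's lemma gives
$\tr(aH(u))\geq\liminf\tr(aH(u_j))$ almost everywhere. This proves (2).

For (3), let $\rho$ be the density in question. If $u$ is bounded, its
mollifications $u_\delta$ satisfy $H(u_\delta)\to H(u)$ almost everywhere and
$(dd^cu_\delta)^n\to(dd^cu)^n$ weakly. So $\rho\geq c_n\det H(u)$ by Fatou's
lemma. In general we apply this to $u_k=\max(u,-k)$ on the set $\{u>-k\}$, and
use (1). Conversely, $(dd^cu_k)^n\geq1_{\{u>-k\}}\rho\,dV$. The mixed
Monge-Amp\`ere inequality \cite{K1}, applied to $u_k$ and a quadratic form,
gives
\[
\tr\bigl(a\,(u_k)_{j\bar l}\bigr)\geq n(\rho/c_n)^{1/n}1_{\{u>-k\}}\,dV
\]
as measures. Now let $k\to\infty$ and use \eqref{eq:lin}.
\end{proof}

We will also use that $\log\det$ is concave and increasing on positive matrices.

\subsection{The $g$-Monge-Amp\`ere measure}

Fix a smooth metric $\phi_0\in PSH(X,L)^T$. Every $\psi\in PSH(X,L)^T$ is a
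decreasing limit of smooth elements of $PSH(X,L)^T$ (use \cite{CGZ} and average
over $T$). We need the following facts from \cite[Theorems 1.1 and 2.7]{BWN},
where $g$ is continuous.
\begin{itemize}
\item The measure $MA_g(\psi)$ depends linearly and positively on $g$. It equals
$MA(\psi)$ if $g=1$, and $g(m_\psi)MA(\psi)$ if $\psi$ is smooth. For $g\geq0$
its mass is at most $\int g\,d\nu$.
\item If $\psi_j$ and $\psi_j'$ decrease to locally bounded metrics $\psi$ and
$\psi'$, then $MA_g(\psi_j)\to MA_g(\psi)$ and
$(\psi'_j-\phi_0)MA_g(\psi_j)\to(\psi'-\phi_0)MA_g(\psi)$ weakly.
\item In general, for $g\geq0$, $MA_g(\psi)$ is the increasing limit of the
restrictions of $MA_g(\max(\psi,\phi_0-k))$ to the sets $\{\psi>\phi_0-k\}$.
\end{itemize}

\begin{prop}\label{prop:ac}
For $\psi\in PSH(X,L)^T$ and continuous $g$,
\[
MA_g(\psi)_\ac=g(m_\psi)MA(\psi)_\ac .
\]
In particular,
\begin{equation}\label{eq:mass}
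(m_\psi)_*MA(\psi)_\ac\leq\nu .
\end{equation}
\end{prop}

\begin{proof}
Replacing $\psi$ by $\max(\psi,\phi_0-k)$ does not change $m_\psi$ on
$\{\psi>\phi_0-k\}$. So we may assume that $\psi$ is locally bounded. Let smooth
metrics $\psi_j$ decrease to $\psi$, and let $g\geq0$. By convexity,
\[
(\gamma_s^*\psi_j-\psi_j)\,MA_g(\psi_j)\geq MA_{\langle s,p\rangle g}(\psi_j).
\]
This inequality passes to the limit. Take absolutely continuous parts, put
$s=\pm te_i$, divide by $t$ and let $t\downarrow0$. We obtain
\[
\langle m_\psi,e_i\rangle\,MA_g(\psi)_\ac=MA_{p_ig}(\psi)_\ac .
\]
By linearity this holds for every continuous $g$. The first claim follows for
polynomials by induction on the degree, and then in general by uniform
approximation. The mass bound now gives \eqref{eq:mass}.
\end{proof}

\subsection{A comparison principle}

\begin{prop}\label{prop:comp}
Let $\phi$ be a transport potential for $(\mu,g)$, and let
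$\psi\in PSH(X,L)^T$. Suppose that the density of $g(m_\psi)MA(\psi)_\ac$ is
strictly larger than that of $\mu$ almost everywhere on $\{\psi>\phi\}$. Then
$\psi\leq\phi$.
\end{prop}

\begin{proof}
Let $\Psi=\max(\phi,\psi)$. Almost everywhere on $\{\Psi=\phi\}$ we have
$m_\Psi=m_\phi$ and, by Lemma \ref{lem:hess}(1), $H(\Psi)\geq H(\phi)$. The same
holds with $\psi$ in place of $\phi$. By Lemma \ref{lem:hess}(3),
$g(m_\Psi)MA(\Psi)_\ac\geq\mu$, with strict inequality of densities on
$\{\psi>\phi\}$. But by \eqref{eq:mass} the mass of the left-hand side is at
most $\int g\,d\nu=\mu(X)$. So $\psi\leq\phi$ almost everywhere, and hence
everywhere.
\end{proof}

\subsection{Coordinates along the orbits}\label{sub:box}

The orbits of the complexified torus are locally free outside a proper analytic
subset of $X$. Through a point outside this subset, choose a small polydisc
$U\subset\C^{n-r}$ transverse to the orbit. The map
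\[
\C^r\times U\to X,\qquad(\zeta,z)\mapsto e^{\zeta/2}\cdot z,
\]
is a local biholomorphism. Countably many such maps cover almost all of $X$.
Trivialize $L$ over $U$ and extend the trivialization by the action. Then
$\phi\in PSH(X,L)^T$ becomes a psh function $u$ which depends only on
$s=\operatorname{Re}\zeta$ and $z$. The action of $\gamma_s$ is translation, and
$m_\phi=\nabla u$, where from now on $\nabla$ denotes the gradient in $s$.

\section{Rounding corners}\label{sec:round}

In this section $u$ is a psh function on $\C^r\times U$ which is independent of
$\operatorname{Im}\zeta$, and whose subgradients in $s$ lie in a compact set. We
regard it as a function of $x=(s,z)\in\R^r\times U$. We fix a unit vector
$e\in\R^r$, and write $x+te$ for $(s+te,z)$.

\subsection{The operator $\cR$}

Fix $\ell_0>0$. A \emph{profile} is a function $\chi(\ell,\lambda)$ on
$[0,\ell_0]\times[0,1]$ of one of two types. To each we attach two functions
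$\Gamma$ and $\sigma$ on $(0,\ell_0]$.
\begin{itemize}
\item[(I)] $\chi=\eta\,\ell^b\sin\pi\lambda$, where $\eta>0$ and $b\geq2$. Put
\[
\Gamma=b(b-1)/\pi^2,\qquad\sigma=4b\eta\,\ell^{b-1}.
\]
\item[(II)] $\chi=a(\ell)\,\ell^2\lambda(1-\lambda)$, where $a$ is smooth,
positive and non-decreasing on $(0,\ell_0]$, and $\ell a(\ell)$ is convex. Put
\[
\Gamma=(\ell a)'/a,\qquad\sigma=(\ell^2a)'.
\]
\end{itemize}
In both cases, for $\ell>0$ and $0<\lambda<1$,
\begin{equation}\label{eq:profile}
\chi_{\lambda\lambda}<0,\qquad0<\chi_\ell\leq\lambda(1-\lambda)\,\sigma(\ell).
\end{equation}
For type (I) this uses $\sin\pi\lambda\leq4\lambda(1-\lambda)$.

For $y\in\R$ let
\[
P_yu(x)=\inf_{t\in\R}\bigl(u(x+te)-yt\bigr).
\]
On each line in the direction $e$, this is the highest affine minorant of $u$ of
slope $y$, or $-\infty$ if there is none. Define
\begin{equation}\label{eq:R}
\cR u=\sup\bigl\{\lambda P_{y_+}u+(1-\lambda)P_{y_-}u
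+\chi(y_+-y_-,\lambda)\bigr\},
\end{equation}
where the supremum is over $0\leq y_+-y_-\leq\ell_0$ and $0\leq\lambda\leq1$,
with the convention $0\cdot(-\infty)=0$.

\begin{lem}\label{lem:R}
The operator $\cR$ has the following properties.
\begin{enumerate}
\item The supremum is attained, $\cR u$ is psh, and
$u\leq\cR u\leq u+\max\chi$. If $u_j$ decreases to $u$, and the subgradients lie
in a fixed compact set, then $\cR u_j$ decreases to $\cR u$.
\item Suppose that $u$ is finite and $\cR u=u$ on a segment of length $S$ in the
direction $e$. If the restriction of $u$ to the line has subgradients
$y_-<y_+$ at the two endpoints, with $\ell=y_+-y_-\leq\ell_0$, then
\[
S\geq4\chi(\ell,1/2)/\ell .
\]
\end{enumerate}
\end{lem}

\begin{proof}
By Kiselman's minimum principle \cite{Ki}, $P_yu$ is psh or identically
$-\infty$. It is jointly upper semi-continuous in $(x,y)$, being an infimum of
such functions. The slopes $y_\pm$ in \eqref{eq:R} may be restricted to a
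compact interval. So $\cR u$ is the maximum of an upper semi-continuous compact
family of psh functions, and such a maximum commutes with decreasing limits.
Taking $y_+=y_-$ to be a subgradient gives $\cR u\geq u$. The upper bound holds
because $P_yu\leq u$.

For (2), let $x$ be a point of the segment at which $(y_++y_-)/2$ is a
subgradient, and let $d_\pm$ be its distances to the endpoints. By convexity,
$P_{y_\pm}u(x)\geq u(x)-\ell d_\pm/2$. Taking $\lambda=1/2$ in \eqref{eq:R}
gives $u(x)\geq u(x)-\ell S/4+\chi(\ell,1/2)$.
\end{proof}

\subsection{The gain in Monge-Amp\`ere mass}

Fix $S_0>0$. For an open set $\Omega\subset\R^r\times U$, let $\Omega'$ be the
open set of points $x$ with $x+[-S_0,S_0]e\subset\Omega$.

\begin{prop}\label{prop:sub}
Let $g$ be an upper semi-continuous log-concave function on $\R^r$, let
$h\in L^1_{loc}(\Omega)$, let $\varepsilon$ be a continuous non-decreasing
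function on $(0,S_0]$, and let $\tau>0$. Assume the following.
\begin{itemize}
\item[(a)] $g(\nabla u)\det H(u)\geq e^h$ almost everywhere in $\Omega$.
\item[(b)] For $0<S\leq S_0$, $0<\lambda<1$ and almost every $x\in\Omega'$,
\[
\lambda h\bigl(x+(1-\lambda)Se\bigr)+(1-\lambda)h(x-\lambda Se)
\geq h(x)-\varepsilon(S).
\]
\item[(c)] $u(x+S_0e)+u(x-S_0e)\leq2u(x)+B$ for all $x$, where
$B<S_0\ell_0/2$.
\item[(d)] $\sigma(\ell)\leq S_0$ and
$\Gamma(\ell)>\tau e^{\varepsilon(\sigma(\ell))}$ for $0<\ell\leq\ell_0$.
\end{itemize}
Then $w=\cR u$ satisfies
\[
g(\nabla w)\det H(w)>\tau e^h
\quad\text{almost everywhere on }\Omega'\cap\{w>u\}.
\]
\end{prop}

\begin{proof}
We may assume that $e$ is the first coordinate vector, and write $x=(t,\xi)$
with $t=s_1$. In Steps 1--3 we assume that $u$ and $h$ are smooth, and we fix a
point $x=(t,\xi)\in\Omega'$ with $w(x)>u(x)$. Put $q=u(\cdot,\xi)$, and let
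\[
v(y,\xi)=\sup_{t'}\bigl(yt'-u(t',\xi)\bigr),\qquad\text{so that}\qquad
P_yu(t,\xi)=yt-v(y,\xi).
\]

\emph{Step 1: the points of contact.} Let $(y_+,y_-,\lambda)$ attain the
supremum \eqref{eq:R} at $x$, and put $\ell=y_+-y_-$. Since
\begin{equation}\label{eq:gap}
0<w(x)-u(x)\leq\chi(\ell,\lambda),
\end{equation}
we have $\ell>0$ and $0<\lambda<1$, and $v$ is finite at $y_\pm$. Define
\[
S=\frac{\chi_\ell(\ell,\lambda)}{\lambda(1-\lambda)},\qquad
t_+=t+(1-\lambda)S,\qquad t_-=t-\lambda S,\qquad x_\pm=(t_\pm,\xi).
\]
By \eqref{eq:profile} and (d), $S\leq\sigma(\ell)\leq S_0$. Hence
$x_\pm\in\Omega$.

Decreasing $y_+$ cannot increase the expression in \eqref{eq:R}. So the left
derivative of $v$ at $y_+$ is at most $t+\chi_\ell/\lambda=t_+$. Since $q$ is
differentiable, this means that $q'(t_+)\geq y_+$. In the same way
$q'(t_-)\leq y_-$. By (c), $q'$ increases by at most $2B/S_0<\ell_0$ on any
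interval of length $S_0$. Therefore $\ell<\ell_0$. We may thus vary $y_\pm$ in
both directions, which gives
\[
q'(t_\pm)=y_\pm .
\]
By (a), $H(u)$ is positive definite at $x_\pm$. So $v$ is smooth near
$(y_\pm,\xi)$, and $v''_\pm:=v_{yy}(y_\pm,\xi)=1/q''(t_\pm)$.

\emph{Step 2: flatness at the points of contact.} We claim that
\begin{equation}\label{eq:gain}
\frac{\ell^2\,v''_\pm}{|\chi_{\lambda\lambda}|}\geq\Gamma(\ell).
\end{equation}
By symmetry it is enough to consider $y_+$.

For type (I), the second order condition in $y_+$, with $y_-$ and $\lambda$
fixed, reads $\lambda v''_+\geq\chi_{\ell\ell}$. Since
$\ell^2\chi_{\ell\ell}/|\chi_{\lambda\lambda}|=b(b-1)/\pi^2$, the claim follows.

For type (II), we vary $y_+$ with $y_-$ and $y_0=\lambda y_++(1-\lambda)y_-$
fixed. The quantity $O=\lambda v(y_+)+(1-\lambda)v(y_-)-\chi$ is then at a
minimum, and
\[
\ell O=(y_0-y_-)\bigl(v(y_+)-\ell a(\ell)(y_+-y_0)\bigr)+(y_+-y_0)\,v(y_-).
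\]
At the minimum $(\ell O)''=2O'+\ell O''\geq0$. Hence
\[
v''_+\geq(\ell a)''(y_+-y_0)+2(\ell a)'\geq2(\ell a)' .
\]
Since $|\chi_{\lambda\lambda}|=2a\ell^2$, the claim follows again.

\emph{Step 3: a test function.} Keep $y_\pm$ fixed, put $u_\pm=P_{y_\pm}u$, and
let
\[
\Theta=\max_{0\leq\lambda'\leq1}
\bigl(\lambda'u_++(1-\lambda')u_-+\chi(\ell,\lambda')\bigr).
\]
Then $\Theta\leq w$, with equality at $x$. Since $\chi_{\lambda\lambda}<0$ and
$0<\lambda<1$, the function $\Theta$ is smooth near $x$. At $x$ we have
\begin{align*}
\nabla\Theta&=\lambda\nabla u(x_+)+(1-\lambda)\nabla u(x_-),\\
H(\Theta)&=\lambda H(u_+)+(1-\lambda)H(u_-)
+\frac{\partial(u_+-u_-)\otimes\bar\partial(u_+-u_-)}{|\chi_{\lambda\lambda}|}.
\end{align*}
The first row and column of $H(u_\pm)$ vanish. The remaining block $W_\pm$ is
the Schur complement of the entry $u_{1\bar1}=q''/4$ in $H(u)(x_\pm)$, as one
sees by differentiating the minimum that defines $P_{y_\pm}u$. Therefore
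\[
\det W_\pm=4v''_\pm\det H(u)(x_\pm).
\]
Moreover $\partial(u_+-u_-)/\partial\zeta_1=\ell/2$. So
\begin{align*}
\det H(\Theta)&=\frac{\ell^2}{4|\chi_{\lambda\lambda}|}
\det\bigl(\lambda W_++(1-\lambda)W_-\bigr)\\
&\geq\Gamma(\ell)\,\bigl(\det H(u)(x_+)\bigr)^\lambda
\bigl(\det H(u)(x_-)\bigr)^{1-\lambda},
\end{align*}
by the concavity of $\log\det$ and \eqref{eq:gain}. The log-concavity of $g$,
together with (a) and (b), now gives
\[
g(\nabla\Theta)\det H(\Theta)\geq
\Gamma(\ell)\,e^{\lambda h(x_+)+(1-\lambda)h(x_-)}
\geq\Gamma(\ell)\,e^{-\varepsilon(\sigma(\ell))}e^{h(x)} .
\]
Suppose that $x$ is good for $w$ and that $\nabla w(x)$ exists, which is true
for almost every $x$. Then $\nabla w(x)=\nabla\Theta(x)$, and Lemma
\ref{lem:hess}(1) yields
\begin{equation}\label{eq:smooth}
g(\nabla w)\det H(w)\geq\Gamma(\ell)\,e^{-\varepsilon(\sigma(\ell))}e^{h}
\quad\text{at }x.
\end{equation}

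\emph{Step 4: the general case.} Let $u_\delta$ and $h_\delta$ be the
convolutions of $u$ and $h$ with a radial mollifier on $\C^n$, along a sequence
$\delta\downarrow0$. The functions $\log g(\nabla u)$ and $\log\det H(u)$ have
locally integrable positive parts, and their sum is at least $h$. So both are
locally integrable in $\Omega$. Since $H(u_\delta)$ dominates the mollification
of $H(u)$, Jensen's inequality shows that $(u_\delta,h_\delta)$ satisfies (a) on
a slightly smaller set. Conditions (b) and (c) are linear, so they are preserved
as well. Thus \eqref{eq:smooth} holds for $w_\delta=\cR u_\delta$ and
$h_\delta$.

We have $u_\delta\downarrow u$ and, by Lemma \ref{lem:R},
$w_\delta\downarrow w$. Almost everywhere, $h_\delta\to h$ and, by convexity in
$s$, $\nabla w_\delta\to\nabla w$. Let $x\in\Omega'$ satisfy $w(x)>u(x)$. By
\eqref{eq:gap}, the values of $\ell$ which occur at $x$ stay bounded away from
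zero as $\delta\to0$. By (d) there is therefore a number $\tau_x>\tau$ with
\[
g(\nabla w_\delta)\det H(w_\delta)\geq\tau_xe^{h_\delta}\quad\text{at }x
\]
for all small $\delta$, provided that $x$ lies outside a null set. The upper
semi-continuity of $g$ and Lemma \ref{lem:hess}(2) conclude the proof.
\end{proof}

\section{Regularity of the complex transport map}\label{sec:proofs}

\subsection{Reduction to a log-concave weight}

Let $\phi$ be as in Theorem \ref{thm:holder}, and extend $g_0$ by zero outside
$P$. The two measures in \eqref{eq:mass}, with $\psi=\phi$, give the same
integral to $g$. Hence they agree on $\{g>0\}=\{g_0>0\}$. It follows that $\phi$
is also a transport potential for $(f'\mu_0,g_0)$, where
\[
f'=f/g_1(m_\phi),\qquad\sup f'/\inf f'\leq\Lambda .
\]
In the coordinates of Section \ref{sub:box} this reads
\begin{equation}\label{eq:loc}
g_0(\nabla u)\det H(u)=e^h,\qquad h=h_0+\log f',
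\end{equation}
where $h_0\in L^1_{loc}$ and $h_0+\kappa|s|^2/2$ is convex in $s$.

\subsection{An estimate at unit scale}

The next lemma is proved by the second difference argument of \cite{C3}.

\begin{lem}\label{lem:base}
For all $s\in\R^r$,
\[
\gamma_s^*\phi+\gamma_{-s}^*\phi\leq2\phi+2D|s|\sqrt{1+2\log\Lambda+\kappa|s|^2}.
\]
\end{lem}

\begin{proof}
Put $m_\pm=m_\phi\circ\gamma_{\pm s}$. By convexity, almost everywhere,
\begin{equation}\label{eq:sec}
\gamma_s^*\phi+\gamma_{-s}^*\phi-2\phi\leq|s|\,|m_+-m_-| .
\end{equation}
By \eqref{eq:loc}, $m_\phi$ lies in the support of $g_0$ almost everywhere. If
this support has diameter at most $D$, the claim follows almost everywhere, and
hence everywhere.

Otherwise $g_0e^{|p|^2/2D^2}$ is log-concave. Let $s\neq0$ and
\[
\psi=\tfrac12(\gamma_s^*\phi+\gamma_{-s}^*\phi)-D|s|\sqrt{2\log\Lambda+\kappa|s|^2}.
\]
Then $m_\psi=(m_++m_-)/2$. By \eqref{eq:loc} and the concavity of $\log\det$,
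\[
\log\bigl(g_0(m_\psi)\det H(\psi)\bigr)\geq
h+\frac{|m_+-m_-|^2}{8D^2}-\log\Lambda-\frac{\kappa|s|^2}{2}.
\]
By \eqref{eq:sec}, the right-hand side exceeds $h$ almost everywhere on
$\{\psi>\phi\}$. Proposition \ref{prop:comp} gives $\psi\leq\phi$.
\end{proof}

We also record an elementary fact. Let $q$ be a convex function on $\R^r$ with
$q(x+s)+q(x-s)-2q(x)\leq\theta(|s|)$ for all $x$ and $s$, where $\theta$ is
non-decreasing. Then any subgradients $p$ at $x$ and $p'$ at $x'$ satisfy
\begin{equation}\label{eq:elem}
|p-p'|\leq\theta(2t)/t\qquad\text{whenever }|x-x'|\leq t .
\end{equation}
Indeed, for $|k|=t$,
\[
q(x)+\langle p,x'-x\rangle+\langle p',k\rangle\leq q(x'+k)
\leq q(x)+\langle p,x'+k-x\rangle+\theta(2t).
\]
In particular $q$ is differentiable if $\theta(t)=o(t)$.

\subsection{Proof of Theorem \ref{thm:holder}}\label{sub:pfholder}

Fix a unit vector $e$, and put
\[
S_0=\kappa^{-1/2},\qquad\ell_0=6D\sqrt{1+\log\Lambda}.
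\]
The formulas $P_y\phi=\inf_t(\gamma_{te}^*\phi-yt)$ and \eqref{eq:R} make sense
on all of $X$. As in Lemma \ref{lem:R}, they define a metric
$\cR\phi\in PSH(X,L)^T$, which in the coordinates of Section \ref{sub:box} is
$\cR u$.

We apply Proposition \ref{prop:sub} with $\Omega=\R^r\times U$, $g=g_0$ and
$\tau=1$. Condition (a) is \eqref{eq:loc}. Condition (b) holds with
$\varepsilon=\log\Lambda+1/8$, since
$\kappa\lambda(1-\lambda)S^2/2\leq1/8$. Condition (c) follows from Lemma
\ref{lem:base}, since $2\sqrt2<3$. Take the profile of type (I) with
\[
b=1+4\sqrt\Lambda=1+\frac1\alpha,\qquad\eta=\frac{S_0}{4b\,\ell_0^{\,b-1}} .
\]
Then $\sigma\leq S_0$ and $\Gamma>16\Lambda/\pi^2>e^{1/8}\Lambda$, which is (d).
Propositions \ref{prop:sub} and \ref{prop:comp} give
\[
\cR\phi=\phi\quad\text{everywhere on }X .
\]

Let $\phi(x)>-\infty$, and consider the convex function
$t\mapsto(\gamma_{te}^*\phi-\phi)(x)$. Let $\ell$ be the difference of two of
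its subgradients, taken at points a distance $S\leq S_0$ apart. By Lemma
\ref{lem:base}, $\ell<\ell_0$. Lemma \ref{lem:R}(2) concerns only the
restriction to one line, and it gives
$S\geq4\eta\ell^{b-1}=(S_0/b)(\ell/\ell_0)^{b-1}$. Since $b^{1/(b-1)}\leq2$,
\[
\ell\leq2\ell_0\,(S/S_0)^\alpha .
\]
For $S>S_0$, subdividing the interval gives $\ell\leq4\ell_0S/S_0$. These bounds
hold for every $e$ and at every point of the orbit. So \eqref{eq:elem} applies
to $s\mapsto(\gamma_s^*\phi-\phi)(x)$ with
\[
\theta(t)=C\ell_0\,t\,\bigl((t/S_0)^\alpha+t/S_0\bigr)
\]
and a numerical constant $C$. This proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:lip}}

Keep $S_0$ and $\ell_0$ as above. By Theorem \ref{thm:holder}, on scales
$S\leq S_0$ the function $\log f'$ has modulus of continuity
$\varpi(S)+\varpi(C_1S^\alpha)$ along the orbits, where
$C_1=C_1(\kappa,D,\Lambda)$. So (b) holds with
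\[
\varepsilon(S)=\kappa S^2/8+\varpi(S)+\varpi(C_1S^\alpha),
\]
which is again a Dini modulus. Choose a smooth non-decreasing function $\beta$
on $(0,\ell_0]$ with
\[
1+\beta(\ell)>e^{\varepsilon(S_0\ell/\ell_0)},\qquad
\int_0^{\ell_0}\beta(t)\,\frac{dt}t<\infty .
\]
For instance, take a smooth average of $e^{\varepsilon(S_0t/\ell_0)}-1+t$ over
$t\in[\ell,2\ell]$. Put
\[
a(\ell)=\frac{S_0}{\ell_0\,(2+\beta(\ell_0))}
\exp\Bigl(-\int_\ell^{\ell_0}\beta(t)\,\frac{dt}t\Bigr).
\]
Then $(\ell a)'=a(1+\beta)$ is non-decreasing, so $a$ defines a profile of type
(II). It has
\[
\Gamma=1+\beta,\qquad\sigma=\ell a\,(2+\beta)\leq S_0\ell/\ell_0 .
\]
Thus (d) holds with $\tau=1$, and $\cR\phi=\phi$ as before. Now Lemma
\ref{lem:R}(2) gives $S\geq a(\ell)\ell\geq a(0+)\ell$. The number $a(0+)$ is
positive and depends only on $\kappa,D,\Lambda$ and $\varpi$. We conclude by
subdivision and \eqref{eq:elem}. \qed

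\subsection{Proof of Theorem \ref{thm:global}}

By Theorem \ref{thm:holder}, for unit vectors $e$ and $0<t\leq1$,
\begin{equation}\label{eq:quot}
\Bigl|\langle m_\phi,e\rangle-\frac{\gamma_{te}^*\phi-\phi}{t}\Bigr|\leq Ct^\alpha
\end{equation}
wherever $\phi$ is finite. If $\phi$ is finite and continuous on an open set,
then $m_\phi$ is a locally uniform limit of continuous functions there. This
proves the first statement.

In the second situation we may take $dV$ to be invariant. By Proposition
\ref{prop:ac}, Theorem \ref{thm:holder} applies with $\mu_0=dV$, $g_0=1_P$ and
$g_1=g$. Since $(\inf g)MA(\phi)\leq MA_g(\phi)$, the measure $MA(\phi)$ is
absolutely continuous, and
\begin{equation}\label{eq:unw}
MA(\phi)=\frac{f}{g(m_\phi)}\,dV .
\end{equation}
It has mass one, because equality holds in \eqref{eq:mass}. By the uniqueness of
solutions of full mass \cite{Di} and by Ko\l{}odziej's theorem for bounded
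densities \cite{K2}, $\phi$ is H\"older continuous, say with exponent $\beta_0$.
So \eqref{eq:quot} gives
\[
|m_\phi(x)-m_\phi(x')|\leq C\bigl(t^\alpha+d(x,x')^{\beta_0}/t\bigr).
\]
Taking $t=d(x,x')^{\beta_0/(1+\alpha)}$ shows that $m_\phi$ is H\"older
continuous.

Finally we use the theorem of Li, Wang and Zheng \cite{LWZ}: on a compact
K\"ahler manifold, the solution of the complex Monge-Amp\`ere equation with a
positive $C^{\beta'}$ density, $0<\beta'<1$, satisfies a global $C^{2,\beta'}$
estimate. (For $n=1$ this is the linear Schauder estimate.) If $f$ and $g$ are
$C^\beta$, the density in \eqref{eq:unw} is $C^{\beta'}$ for some $\beta'>0$. So
$\phi\in C^{2,\beta'}$ and $m_\phi\in C^1$. The density is then $C^\beta$, and a
second application gives $\phi\in C^{2,\beta}$. \qed

\section{The real Monge-Amp\`ere equation}\label{sec:real}

We regard a convex function $u$ on $\R^n$ as a psh function of $\zeta\in\C^n$
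which depends only on $\operatorname{Re}\zeta$. Then $4H(u)$ is the Alexandrov
Hessian $D^2u$.

\subsection{Proof of Theorem \ref{thm:brenier}}

Suppose first that $g=g_1g_0$ has compact support. After a translation, the
support lies in the moment polytope of $(\mathbb P^n,\mathcal O(d))$ for some
$d$. The Brenier potential $u$ has its subgradients in this polytope, so it
defines an invariant positively curved metric on $\mathcal O(d)$. By McCann's
theorem \cite{M2},
\[
g(\nabla u)\det D^2u=fe^{-V}\quad\text{almost everywhere}.
\]
The measure $\nu$ is normalized Lebesgue measure. So, after multiplying $g$ by a
constant, this metric is a transport potential, and Theorems \ref{thm:holder}
and \ref{thm:lip} apply.

In general, restrict $g$ to the ball of radius $R$ and renormalize. This
preserves the hypotheses. The corresponding maps $\nabla u_R$ satisfy the stated
estimates uniformly in $R$. They are bounded at the origin, because they are
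equicontinuous and their image measures form a tight family. A subsequence
converges locally uniformly to the gradient of a convex function, which sends
$fe^{-V}dx$ to $g\,dp$. By McCann's uniqueness theorem \cite{M1}, this is the
Brenier map. \qed

\subsection{Proof of the regularity statement in Theorem \ref{thm:local}}

We work near the origin. Let $B_R$ be a ball whose closure lies in the domain.
Extend $u$ from $B_R$ to a convex function on $\R^n$ with finite Lipschitz
constant $K$. Put $\ell_0=5K$, so that (c) holds for every $S_0$.

To treat $\alpha=1/(4\sqrt\Lambda)$, take a profile of type (I) with
$b=1+1/\alpha$. To treat $\alpha<1/\Lambda$, take a profile of type (II) with
$a=\eta\ell^{1/\alpha-1}$, for which $\Gamma=1/\alpha$. In both cases $\Gamma$
is a constant larger than $\Lambda$. Choose $\tau$ and $\theta>0$ with
\[
(1+\theta)^n\Lambda<\tau<\Gamma .
\]
For $x_0\in\overline B_{R/4}$, let $d_{x_0}\geq0$ be the difference between $u$
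and a supporting affine function at $x_0$. By strict convexity and compactness
there is a number $d_0>0$ such that $d_{x_0}\geq d_0$ on $\partial B_{R/2}$ for
all such choices. Take $S_0<R/2$ with $S_0\ell_0/4<\theta d_0$, and then take
$\eta$ so small that $\sigma\leq S_0$. By \eqref{eq:profile},
$\max\chi\leq S_0\ell_0/4$. None of these choices depends on the direction $e$.

Apply Proposition \ref{prop:sub} with $\Omega=B_R$, $g=1$, $e^h=4^{-n}$ and
$\varepsilon=0$. The convex function $w=\cR u$ satisfies $\det D^2w>\tau$ almost
everywhere on $B_{R/2}\cap\{w>u\}$. Since $w-u\leq\max\chi<\theta d_0$, the open
set
\[
O=B_{R/2}\cap\{w>u+\theta d_{x_0}\}
\]
is relatively compact in $B_{R/2}$. The two convex functions agree on
$\partial O$, so their subgradient images satisfy
$\partial w(O)\subset\partial(u+\theta d_{x_0})(O)$. Hence
\[
\tau|O|\leq|\partial w(O)|\leq(1+\theta)^n\Lambda\,|O| .
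\]
So $O$ is empty, and $w(x_0)=u(x_0)$.

Thus $\cR u=u$ on $B_{R/4}$, for every $e$. By Lemma \ref{lem:R}(2), the slope
of $u$ along a segment of length $S$ in $B_{R/4}$ increases by at most
$CS^\alpha$. The proof of \eqref{eq:elem} now shows that $u$ is $C^{1,\alpha}$
near the origin. \qed

\subsection{Sharpness of the exponent}

Let $0<\alpha\leq1/10$. We construct a strictly convex function $u$ on $\R^3$
such that
\begin{equation}\label{eq:ex}
c\alpha^2\leq\det D^2u\leq C,\qquad u(x,0)=A|x|^{1+\alpha},\quad A>0,
\end{equation}
where $c$ and $C$ are numerical constants. Multiplying $u$ by a constant and
adding the squares of $n-3$ further variables then gives the second part of
Theorem \ref{thm:local}.

Write $(x,y)\in\R\times\R^2$ and $\rho=|y|$, and put
\[
p=1+\alpha,\quad l=\frac4{1+3\alpha},\quad k=pl,\quad j=(1-\alpha)l,\quad
\beta=\frac{1-\alpha}2,\quad N=\frac6\alpha .
\]
Then $3.3<k<4$, and
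\[
j=2k-4=2l-k,\qquad l\beta=k-2,\qquad\beta+2/l=p .
\]
Let $A=1-(\frac k2-1)N^{-p}\geq\frac12$. Define $u(0)=0$, and elsewhere
\[
u=\begin{cases}
\frac p2\,x^2\rho^{-j}+(2-\frac p2)\rho^k,&|x|\leq\rho^l,\\[2pt]
|x|^p+\rho^k,&\rho^l\leq|x|\leq N\rho^l,\\[2pt]
A|x|^p+\frac k2N^{-\beta}|x|^\beta\rho^2,&|x|\geq N\rho^l .
\end{cases}
\]
The values and the $x$-derivatives agree on the first interface. The values and
the $\rho$-derivatives agree on the second. So $u$ is $C^{1,1}$ away from the
origin, and it is differentiable at the origin.

In the first region put $t=x^2\rho^{-2l}\in[0,1]$. Then $u_{xx}=p\rho^{-j}$, and
the Schur complement of this entry has the two eigenvalues
\[
\Bigl((2-\tfrac p2)k(k-1)-\tfrac p2j(j-1)t\Bigr)\rho^{k-2},\qquad
\Bigl((2-\tfrac p2)k-\tfrac p2jt\Bigr)\rho^{k-2}.
\]
Both brackets lie between positive numerical constants. Since $j=2k-4$, so does
$\det D^2u$.

In the second region $D^2u$ is positive definite, and
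\[
\det D^2u=p\,\alpha\,k^2(k-1)\,\bigl(\rho^l/|x|\bigr)^{1-\alpha}
\in[c\alpha^2,C\alpha].
\]

In the third region $D^2_yu=kN^{-\beta}|x|^\beta I$. The Schur complement of
this block is
\[
Ap\alpha|x|^{\alpha-1}-\tfrac k2\beta(1+\beta)N^{-\beta}|x|^{\beta-2}\rho^2 .
\]
Here $N^{-\beta}|x|^\beta\rho^2\leq N^{-p}|x|^p$. So the second term is at most
$\frac32N^{-1}|x|^{\alpha-1}=\frac\alpha4|x|^{\alpha-1}$ in absolute value, and
the Schur complement lies between $\frac\alpha4|x|^{\alpha-1}$ and
$2\alpha|x|^{\alpha-1}$. Hence $\det D^2u$ is comparable to
$\alpha N^{\alpha-1}$, and thus to $\alpha^2$.

Away from the origin, $D^2u$ is therefore locally uniformly positive definite.
It follows that $u$ is strictly convex. Its Monge-Amp\`ere measure has no atom
at the origin, where $u$ is differentiable, and elsewhere it has density
$\det D^2u$. This proves \eqref{eq:ex}. \qed

\end{document}
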